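\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
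\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\plecgp}{\Gamma^{\mathrm{pl}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Plectic action on Hilbert--Siegel varieties]{Plectic Galois action on the cohomology of Hilbert--Siegel modular varieties}
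\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the plectic conjecture of Nekov\'a\v{r}--Scholl for the Shimura varieties of $\PGSp_{2n}$ over a totally real field $F$, for every $n$, when the level and the odd prime $p$ are prime to the discriminant of $F$.
That is, the \'etale cohomology complex with coefficients in $\Z/p^k$ lifts canonically to the derived category of representations of the full plectic Galois group.
There is no hypothesis on residual representations.
In degree zero we recover the plectic action on connected components.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The plectic conjecture of Nekov\'a\v{r}--Scholl \cite[Conj.\ 6.1]{NS} predicts that the cohomology of certain Shimura varieties has more symmetries than Galois theory provides.
Leonhardt \cite{Le}, following Nekov\'a\v{r} \cite{Ne1}, constructed these symmetries on two zero-dimensional objects attached to a Hilbert modular variety: its CM points and its connected components.
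Here we construct them on the whole integral cohomology complex, for Hilbert--Siegel varieties of any genus.

Let $F$ be a totally real field of degree $r$, and let $\Sigma=\Gamma_\Q/\Gamma_F$ be its set of embeddings.
The plectic Galois group $\plecgp\cong S_\Sigma\ltimes\Gamma_F^\Sigma$ contains the absolute Galois group $\Gamma_\Q$.
For $n\geq1$ put
\[
G=\Res_{F/\Q}\PGSp_{2n},\qquad G(\Z_\ell)=\PGSp_{2n}(\cO_F\otimes\Z_\ell).
\]
The Hilbert--Siegel varieties $\Sh_K$, for neat $K\subset G(\A_f)$, are defined over $\Q$ and have dimension $d=rn(n+1)/2$.
We call $K$ \emph{prime to} a finite set $R$ of primes if $K=K^R\prod_{\ell\in R}G(\Z_\ell)$ with $K^R\subset G(\A_f^R)$.

\begin{mainthm}[Theorem \ref{thm:main}]\label{thm:A}
Let $p$ be an odd prime.
Let $R$ be a finite set of primes, not containing $p$, such that every subfield of $F$ other than $\Q$ ramifies at some prime of $R$.
Then for all neat $K$ prime to $R$ and all $k\geq1$, the complex
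\[
R\Gamma(\Sh_{K,\Qbar},\Z/p^k)
\]
lifts canonically from the derived category of smooth $\Gamma_\Q$-modules to that of smooth $\plecgp$-modules.
The same holds for the local system attached to any finite $\Z/p^k[K^R]$-module.
The lifts are compatible with change of coefficients, change of level, and the Hecke action of $G(\A_f^R)$.
\end{mainthm}

By Minkowski's theorem, this applies whenever $p$ and the level are prime to the discriminant of $F$.
If $F/\Q$ has no intermediate fields, it is enough that one ramified prime divides neither $p$ nor the level.
Passing to limits, we obtain plectic actions on cohomology with coefficients in $\Z_p$ or in automorphic local systems, and on completed cohomology.

The proof rests on a rigidity theorem.
Let $\cC$ be the cohomology complex, with coefficients in $\Q_p/\Z_p$, of the tower of all levels prime to $R$.

\begin{mainthm}[Theorems \ref{thm:rigid} and \ref{thm:detect}]\label{thm:B}
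As a complex of smooth representations of $G(\A_f^R)$, $\cC$ has no negative self-extensions, and its endomorphism ring $\cE$ is profinite.
An element of $\cE$ vanishes as soon as it kills the cohomology of all cuspidal representations of generic weight with a Steinberg component.
\end{mainthm}

On the cohomology of such a representation, $\Gamma_\Q$ acts by a tensor induction, and this action has an evident plectic extension.
So the problem is to show that certain explicit operators are integral, i.\,e.\ lie in $\cE$.
For $\Gamma_F^\Sigma$ we use limits of partial Frobenii.
The real difficulty is the symmetric group, of which $\Gamma_\Q$ may supply only a small part.
The theory of Fargues--Scholze gives integral permutation operators at a non-split prime, but they refer to a local tensor decomposition which need not be the global one.
We let the Frobenius of that prime tend to an element of an inertia group at a prime of $R$, perturbed by the inertia of a Taylor--Wiles prime.
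This forces the local Casimir operator to converge to the global one.
The transpositions are then recovered from the Casimir operator by a Hartogs argument.

We do not prove every case of the conjecture for these varieties.
We exclude $p=2$ and do not treat intersection cohomology.
Without the hypothesis on $R$, Theorem \ref{thm:main} gives only an explicit subgroup of finite index in $\plecgp$.
For $n\geq2$ we use the Galois representations of Kret--Shin \cite{KS}, and so inherit their reliance on Arthur's classification.
We also use the Igusa stacks of the preprint \cite{DHKZ2}.

For $n=1$, plectic actions on the rational cohomology groups come from the work of Nekov\'a\v{r} \cite{Ne2} and Davidescu--Scholl \cite{DS}, and Jiang--Pan \cite{JP} construct an action of the plectic Lie algebra on locally analytic completed cohomology.
Li-Huerta proved an analogue of the conjecture over function fields \cite{LH1} and a version for local Shimura varieties \cite{LH2}.
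For partial Frobenii and the local plectic conjecture at split primes, see Lee \cite{Lee} and Daniels--van Hoften--Kim--Zhang \cite{DHKZ2}; the latter also report on work of Feng--Tamiozzo--Zhang at general primes.
The origins of individual arguments are indicated where they are used.

\subsection*{Structure of the article}
Section \ref{se:setup} introduces the complexes and Galois representations that we need.
Section \ref{se:rigid} proves Theorem \ref{thm:B}.
In Section \ref{se:plectic} we construct the action of $\Gamma_F^\Sigma$ (\S\ref{sse:base}) and of the transpositions (\S\ref{sse:aux}, \S\ref{sse:transp}), and deduce Theorem \ref{thm:A}.
Section \ref{se:pi0} compares the action in degree zero with that of \cite{Le}.

\section{Set-up}\label{se:setup}

\subsection{Notation}

The prime $p$ is odd, and we fix $\mathbb{C}\cong\Qbar_p$.
Number fields lie in $\Qbar$, and $E$ is the Galois closure of $F$.
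We write $\Gamma^1_L\subset\Gamma_L$ for the kernel of the $p$-adic cyclotomic character $\chi_{\mathrm{cyc}}$ of a number field $L$.
A \emph{Frobenius element} is a lift of geometric Frobenius to some decomposition group.
By Chebotarev, every element of $\Gamma_\Q$ is a limit of Frobenius elements at primes tending to infinity.
Limits in compact spaces are taken along a fixed non-principal ultrafilter.
For a locally profinite group $\mathbf H$, let $D(\mathbf H)$ be the bounded below derived $\infty$-category of smooth representations on $p$-primary torsion groups.
Pontryagin duality is written $(-)^\vee$.

We follow \cite[\S3.1]{Le} for the plectic group.
A choice of representatives $s_\tau\in\Gamma_\Q$ of the cosets $\tau\in\Sigma$ identifies $\plecgp$ with $S_\Sigma\ltimes\Gamma_F^\Sigma$, and $\gamma\in\Gamma_\Q$ has coordinates $\gamma_\tau=s_{\gamma\tau}^{-1}\gamma s_\tau$.
The subgroup $\Gamma_F^\Sigma$ and the projection to $S_\Sigma$ do not depend on the choice.
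For $x\in\Gamma_F$, let $x^{(\tau)}\in\Gamma_F^\Sigma$ have coordinate $x$ at $\tau$ and $1$ elsewhere.

Let $\hH=\Spin_{2n+1}$ over $\Z_p$ be the dual group of $\PGSp_{2n}$, with maximal torus $\hT$ and Lie algebra $\mathfrak h$.
Its spin representation $W$ is minuscule, with weights $(\pm\frac12,\dots,\pm\frac12)$.
All representations of $\hH$ in characteristic zero are self-dual, so sign conventions for Langlands parameters and Hodge cocharacters play no role.

\subsection{Cohomology of Hilbert--Siegel varieties}

Fix a finite set $R\not\ni p$ of primes and a compact open subgroup $K_R\subset\prod_{\ell\in R}G(\Q_\ell)$; both are arbitrary until Section \ref{se:plectic}.
Put $\bG=G(\A_f^R)$.
From now on $K$ denotes a compact open subgroup of $\bG$ with $KK_R$ neat, and $X_K=\Sh_{KK_R,\Qbar}$.

Let $Y$ be $\Q_p/\Z_p$ or a finite smooth $K_R$-module of $p$-power order.
Put
\[
\cC(Y)=R\Gamma\big(\varprojlim_K X_K,Y\big),\qquad N(Y)=H^d(\cC(Y)),
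\]
and write $\cC$ and $N$ when $Y=\Q_p/\Z_p$.
We regard $\cC(Y)$ as an object of $D(\bG)$, equipped with a lift to $D(\Gamma_\Q\times\bG)$.
Triangulating the Borel--Serre compactification of $X_K$ shows that
\begin{equation}\label{eq:cells}
\cC(Y)|_K\text{ is a bounded complex of finite sums of copies of }C^\infty(K,Y).
\end{equation}
For a finite $K$-module $M$ of $p$-power order we have
\begin{equation}\label{eq:finitelevel}
R\Gamma(X_K,M)=\RHom_K(M^\vee,\cC).
\end{equation}

\begin{thm}[Scholze, Hansen--Johansson]\label{thm:HJ}
We have $H^j(\cC(Y))=0$ for $j>d$.
Moreover, the map
\[
N^\vee=\varprojlim_KH_d(X_K,\Z_p)\longrightarrow\varprojlim_KH_d^{\mathrm{BM}}(X_K,\Z_p)
\]
is injective.
\end{thm}

\begin{proof}
For $Y=\F_p$ the vanishing holds at every tame level by \cite[Thm 1.4]{HJ}, which builds on \cite{Sch}.
In general, pass to a subgroup of $K_R$ of index prime to $p$ acting on $Y$ through a $p$-group, and use d\'evissage.

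For the second claim we use the stratification of the Borel--Serre boundary in \cite[\S1.4, \S3]{HJ}.
The stratum with linear part $\GL_m$, $1\leq m\leq n$, contributes to completed cohomology only in degrees at most the real dimension of its linear factor plus the complex dimension of its Hermitian factor.
This sum is
\[
\tfrac12rm(m+1)-1+\tfrac12r(n-m)(n-m+1)\leq d-1.
\]
So the completed homology of the boundary vanishes in degree $d$.
\end{proof}

\subsection{Galois representations}

Let $V_\lambda$ be the irreducible algebraic representation of $G$ of highest weight $\lambda=(\lambda_y)_{y\colon F\to\Qbar_p}$, and let $\varrho$ be the half-sum of the positive roots of $\PGSp_{2n}$.
We call $\lambda$ \emph{generic} if it is regular, the $\lambda_y$ are distinct, and no cocharacter $\lambda_y+\varrho$ of $\SO_{2n+1}$ is conjugate into a principal $\PGL_2$ (if $n\geq2$) or into $G_2$ (if $n=3$).
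The other weights lie in finitely many proper affine subspaces.

\begin{defn}
Let $\cP$ be the set of cuspidal automorphic representations $\pi$ of $G(\A)$ with $\pi^{K_R}\neq0$ which are cohomological for a generic $\lambda$ and are a twist of Steinberg at some finite place of $F$.
For $\pi\in\cP$ we consider the finite-dimensional space
\[
V_\pi=\Hom_{\bG}\big(\pi_f^R,\varinjlim_KH^d(X_K,V_\lambda)\big).
\]
\end{defn}

\begin{thm}\label{thm:KS}
For $\pi\in\cP$ there is a continuous $\rho_\pi\colon\Gamma_F\to\GSpin_{2n+1}(\Qbar_p)$ with the following properties.
\begin{enumerate}
\item\label{KS1} For almost all $v$, the semisimple part of $\rho_\pi(\mathrm{Frob}_v)$ is conjugate to $q_v^{n(n+1)/4}$ times the Satake parameter of $\pi_v$. Moreover $\rho_\pi(\Gamma_F^1)\subset\hH(\Qbar_p)$.
\item\label{KS2} Let $v\nmid p$. If $\pi_v$ is spherical, then $\rho_\pi$ is unramified at $v$ modulo the centre. If $\pi_v$ is a subquotient of the principal series of a character $\chi$, then modulo the centre and up to semisimplification, $\rho_\pi$ agrees on inertia with the parameter of $\chi$.
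\item\label{KS3} Every open subgroup of $\Gamma_E^1$ has Zariski dense image in $\hH^\Sigma$ under $\gamma\mapsto(\rho_\pi(\gamma_\tau))_\tau$.
\end{enumerate}
\end{thm}

\begin{proof}
We quote \cite[Thm A]{KS} for $n\geq2$; the same facts are classical for $n=1$.
Parts (i) and (ii) of that theorem give \eqref{KS1}.
By part (i), $\rho_\pi$ modulo the centre is the representation attached to $\pi|_{\Sp_{2n}}$, which satisfies local-global compatibility at all $v\nmid p$ \cite[\S2]{KS}.
Together with the compatibility of Arthur's parameters with parabolic induction \cite{Mou}, this gives \eqref{KS2}.

By part (iii), the Hodge--Tate cocharacters of $\rho_\pi$ in $\SO_{2n+1}$ are the $\lambda_y+\varrho$.
By part (v), its Zariski closure in $\SO_{2n+1}$ is everything, a principal $\PGL_2$, or $G_2$; genericity leaves only the first case.
The group $\SO_{2n+1}$ is simple and has no outer automorphisms.
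So if the image of $\Gamma_E$ in $\SO_{2n+1}^\Sigma$ were not dense, two of its coordinates would be conjugate by Goursat's lemma, and two of the $\lambda_y$ would agree.
Since $\Gamma_E^1$ contains the commutator subgroup of $\Gamma_E$ and $\hH^\Sigma$ is connected, \eqref{KS3} follows.
\end{proof}

Let $W_\pi$ be the spin representation of $\rho_\pi$.
The group $\plecgp$ acts on $\WW_\pi=W_\pi^{\otimes\Sigma}$, with $S_\Sigma$ permuting the factors.
The restriction of $\WW_\pi$ to $\Gamma_\Q$ is the tensor induction of $W_\pi$, which is irreducible by \eqref{KS3}.

\section{Rigidity of the cohomology complex}\label{se:rigid}

\subsection{Cohomology below the middle degree}

Let $\ell\notin R\cup\{2,p\}$ split completely in $F$, and let $I_\ell\subset G(\Z_\ell)$ be the pro-$\ell$ Iwahori subgroup.
Let $\Theta_\ell$ be the Sylow $p$-subgroup of $\F_\ell^\times$, with generator $t$.
We view $\Delta_\ell=\Theta_\ell^{nr}$ inside the diagonal torus of $\prod_{v|\ell}\Sp_{2n}(\cO_{F_v})$, and write its elements as $t^c$ with $c\in\Z^{nr}$.
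Put
\[
D_\ell=\prod_{c}(t^c-1)\in\Z_p[\Delta_\ell],\qquad c\in\{0,\pm1,\pm2\}^{nr}\setminus\{0\}.
\]

\begin{defn}
A smooth $p$-primary torsion representation $M$ of $\bG$ is \emph{small} if there is $b$ such that $D_\ell^b$ kills $M^{I_\ell}$ for all such $\ell$.
\end{defn}

Since $I_\ell$-invariants are exact, smallness is stable under subquotients and extensions.

\begin{lem}\label{lem:negligible}
If $M$ is small, then $\RHom_K(C^\infty(K,Y),M)=0$ for every $p$-primary torsion group $Y$.
\end{lem}

\begin{proof}
By d\'evissage we may take $Y=\F_p$.
The complex is then the derived limit, under corestriction, of $R\Gamma(K',\RHom_{\Z_p}(\F_p,M))$ over open $K'\subset K$.
The modules $M[p]$ and $M/p$ are small.
So it suffices to find, for $M$ small and killed by $p$ and for each $K'$, a subgroup from which corestriction to $K'$ vanishes in all degrees.

Choose $\ell$ with $K'=K'^\ell G(\Z_\ell)$ and with $\Theta_\ell$ so large that $D_\ell^b\neq0$ in $\F_p[\Delta_\ell]$.
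The norm element spans the socle of $\F_p[\Delta_\ell]$, so it is a multiple of $D_\ell^b$ and kills $M^{I_\ell}$.
Corestriction from $K'^\ell I_\ell$ to $K'^\ell I_\ell\Delta_\ell$ is this norm followed by inflation.
Hence it is zero.
\end{proof}

The next proof combines the Oort--Tate description of pro-$\ell$ Iwahori level, as in \cite{HR}, with the use of Artin vanishing on partial compactifications in \cite{CS}.
The principle that only the ordinary locus sees generic representations is familiar from \cite{CS,Kos}.
For $n=1$, completed cohomology below the middle degree is studied in \cite{Pan}.

\begin{prop}\label{prop:small}
For $j<d$ the representation $H^j(\cC(Y))$ is small.
\end{prop}

\begin{proof}
We argue in three steps.

\emph{(a) Reduction to nearby cycles.}
By the Hochschild--Serre spectral sequence for $K_R$, it suffices to treat $R=\emptyset$ and $Y=\Z/p^k$, with an exponent $b$ independent of $k$.
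Let $S/\Z_\ell$ be the smooth PEL moduli space for the subgroup of $\Res_{F/\Q}\GSp_{2n}$ with similitude factor in $\Gm$, at a level which is hyperspecial at $\ell$ and sufficiently small elsewhere.
Let $A$ be its universal abelian scheme.
Let $f\colon S_0\to S$ be the proper morphism classifying, for each $v|\ell$, a chain of $n$ isogenies of degree $\ell$ starting at $A[v^\infty]$, whose composite has Lagrangian kernel in $A[v]$.
The generators of the $nr$ kernels $H_i$ form a torsor $S_1\to S_0[1/\ell]$ under $(\F_\ell^\times)^{nr}\supset\Delta_\ell$.

In the limit over the levels away from $\ell$, each geometric component of the Shimura variety of $G$ with level $I_\ell$ is covered, $\Delta_\ell$-equivariantly, by a component of $S_1$.
This is a pro-$2$ covering, because the cokernel of $\Sp_{2n}(F)\to\PGSp_{2n}(F)$ has exponent $2$.
As $p$ is odd, it is enough to show that $D_\ell^{d+1}$ kills $H^j(S_{1,\Qbar_\ell},\Z/p^k)$ for $j<d$.

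Denote geometric special fibres by a bar.
Let $\mathcal K$ on $\overline S_0$ be the nearby cycles of the direct image of $\Z/p^k$ from $S_1$.
This complex lies in degrees $[0,d]$.
Although $S$ is not proper, $H^j(S_{1,\Qbar_\ell},\Z/p^k)=H^j(\overline S_0,\mathcal K)$ by \cite[Cor.\ 4.6]{LS}.
Let $u_0$ be the inclusion of the ordinary locus of $\overline S_0$.
By excision, it suffices to show that $D_\ell$ kills the stalks of the cohomology sheaves of $\mathcal K$ at non-ordinary points, and that $H^j(\overline S_0,u_{0!}u_0^*\mathcal K)=0$ for $j<d$.

\emph{(b) Non-ordinary points.}
Let $\delta_i$ be the determinant of the map induced by the $i$-th isogeny on Hodge bundles.
Locally $H_i$ has an Oort--Tate equation $z_i^\ell=a_iz_i$.
Both $a_i$ and $\delta_i$ generate the Fitting ideal of $\omega_{H_i}$.
Over a strict henselisation of $S_0$, the torsor $S_1$ is therefore the Kummer cover $z_i^{\ell-1}=\delta_i$.

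The scheme $S_0$, with its chains of Hodge bundles, is \'etale locally isomorphic to a product of $r$ Siegel local models \cite{dJ,Go}.
Each factor classifies chains of subbundles $\omega_0,\dots,\omega_n$ of rank $n$ in the standard lattice chain, with $\omega_0$ Lagrangian.
The transition maps of the lattice chain are diagonal, with one entry $\ell$ and the others $1$.
The Iwahori group scheme preserves each $\delta_i$ up to a unit, and each of its orbits in the special fibre contains a point $y$ at which all the $\omega_i$ are coordinate subspaces.
So we may work at such a point.

The diagonal torus $T\subset\Sp_{2n}^r$ fixes $y$ and acts on the standard affine chart around it.
On this chart $\delta_i$ is an eigenfunction of $T$.
Its weight is the difference of the weights of two consecutive lines $\det\omega_{i,y}$, so its coordinates lie in $\{0,\pm1,\pm2\}$.
Suppose that all these weights vanish.
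The weight of $\det\omega_{0,y}$ has all coordinates $\pm1$, and this forces all $\omega_{i,y}$ in a chain to be spanned by the same basis vectors.
Each transition map is then an isomorphism either on $\omega$ or on the quotient by $\omega$.
So each $H_i$ is \'etale or multiplicative, and the point is ordinary.

At a non-ordinary point there is thus a coordinate cocharacter $\xi$ of $T$ under which the $\delta_i$ have weights $c=(c_i)\neq0$.
Let $u\in\Gm$ act on the Kummer cover by
\[
u\cdot(m,(z_i))=(\xi(u^{\ell-1})m,(u^{c_i}z_i)).
\]
By smooth base change the nearby cycles are $\Gm$-equivariant.
The connected group $\Gm$ fixes $y$, so it acts trivially on the cohomology of the stalk at $y$.
The root of unity $u=t$ acts as the deck transformation $t^c$.
Hence $t^c-1$, and with it $D_\ell$, kills this cohomology.

\emph{(c) The ordinary locus.}
At ordinary points $S_0$ is smooth, and each $H_i$ or its Cartier dual is \'etale.
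So $u_0^*\mathcal K$ is a local system.
Its direct image $\mathcal M$ on the ordinary locus $u\colon\overline S^{\mathrm{ord}}\to\overline S$ is the local system attached to a representation of the Galois group of the Igusa cover, which trivialises the connected part of $A[\ell]$.
Since $f$ is proper, we have to show that $H^j(\overline S,u_!\mathcal M)=0$ for $j<d$.

Let $\iota$ be the inclusion of $\overline S$ into a smooth toroidal compactification.
By \cite[Thm 6.4.1.1]{Lan}, the completed local ring at a boundary point is that of a product $C\times\A^a$.
Here the boundary is a union of coordinate hyperplanes, and the Raynaud extension is pulled back from $C$.
Hence so are the ordinary locus, the Igusa cover and $u_!\mathcal M$.
By regular base change and the K\"unneth formula, $R\iota_*u_!\mathcal M$ vanishes at the non-ordinary boundary points.
Pushing forward to the minimal compactification gives
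\[
R\Gamma(\overline S,u_!\mathcal M)=R\Gamma_c(\overline S^{\min,\mathrm{ord}},R\iota'_*\mathcal M),
\]
where $\iota'$ is the open immersion of $\overline S^{\mathrm{ord}}$.
The scheme $\overline S^{\min,\mathrm{ord}}$ is affine, being the non-vanishing locus of the Hasse invariant, a section of an ample bundle.
The complex $R\iota'_*\mathcal M$ lies in perverse degrees $\geq d$.
Artin vanishing finishes the proof.
\end{proof}

\begin{thm}\label{thm:rigid}
\begin{enumerate}
\item\label{rig1} For a profinite set $S$, the complex $\RHom_\bG(\cC(Y),C^\infty(S,\cC(Y')))$ has no negative cohomology, and its $H^0$ is $\Hom_\bG(N(Y),C^\infty(S,N(Y')))$. In particular $\Hom_{D(\bG)}(\cC(Y),\cC(Y'))$ is left exact in each of $Y$ and $Y'$.
\item\label{rig2} The ring $\cE=\End_{D(\bG)}(\cC)=\End_\bG(N)$ is profinite. It acts continuously on the cohomology of \eqref{eq:finitelevel} and on each $V_\pi$.
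\item\label{rig3} For a profinite group $\Gamma$, the space of lifts of $\cC$ to $D(\Gamma\times\bG)$ is the discrete set of continuous homomorphisms $\Gamma\to\cE^\times$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $M$ be small.
By \eqref{eq:cells} and Lemma \ref{lem:negligible}, $\RHom_K(\cC(Y),M)=0$ for all $K$.
Resolving the trivial representation by the permutation modules on $(\bG/K)^m$, $m\geq1$, we get $\RHom_\bG(\cC(Y),M)=0$.
Note that $C^\infty(S,M)$ is again small.
By Theorem \ref{thm:HJ} and Proposition \ref{prop:small}, we may therefore replace $\cC(Y')$ in \eqref{rig1} by $N(Y')[-d]$.
As $\cC(Y)$ lies in degrees $\leq d$, \eqref{rig1} follows, both for $\bG$ and for $K$.

By \eqref{eq:cells}, $\End_K(N)=\End_{D(K)}(\cC)$ is a cohomology group of a complex of finite sums of copies of $\Z_p[[K]]$.
So it is profinite and acts continuously on the cohomology of \eqref{eq:finitelevel}.
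It contains $\cE$ as a closed subring, which gives \eqref{rig2}.

Objects of $D(\Gamma\times\bG)$ are comodules in $D(\bG)$ for the comonad $C^\infty(\Gamma,-)$.
A comodule structure on $\cC$, with all its coherences, is given by data in the mapping spaces from $\cC$ to $C^\infty(\Gamma^m,\cC)$.
By \eqref{rig1} these spaces are discrete and agree with those for $N$.
So a lift is the same as a smooth action of $\Gamma$ on $N$ commuting with $\bG$, as in the gluing theorem \cite[3.2.4]{BBD}.
This is \eqref{rig3}.
\end{proof}

\subsection{Detection on Steinberg representations}

For a compact open $J\subset G(\Q_p)$ put $\Lambda(J)=\Z_p[[J]]$.
The \emph{rank} of a finitely generated $\Lambda(J)$-module is its rank over the Noetherian domain $\Lambda(J_0)$ divided by $[J:J_0]$, for any uniform open $J_0\subset J$.
Let $\nu=rn^2$ be the number of positive roots of $G$.
The next lemma uses the completed enveloping algebras of Ardakov--Wadsley \cite{AW}.
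For products of $\mathrm{SL}_2$, stronger results are in \cite{Fu,GS}.

\begin{lem}\label{lem:approx}
Given finitely many finitely generated right $\Lambda(J_i)$-modules $M_i$, there is an arithmetic progression $(\lambda_j)$ of generic weights with $\dim V_{\lambda_j}\asymp j^\nu$ and
\[
\dim\big(M_i\otimes_{\Lambda(J_i)}V_{\lambda_j}\big)=\rk(M_i)\dim V_{\lambda_j}+O(j^{\nu-1}).
\]
\end{lem}

\begin{proof}
As $G$ is adjoint, $J_i$ has no non-trivial finite normal subgroup.
So $\Lambda(J_i)$ is prime \cite{AB}, and its ring of fractions is simple Artinian.
Hence some power of $M_i$ becomes free over this ring.
Clearing denominators gives maps in both directions, with torsion cokernels, between that power and a free module of the same rank.
By right exactness we are reduced to torsion modules, and then to the modules $\Lambda(J_0)/a\Lambda(J_0)$, for one arbitrarily small uniform $J_0$ and finitely many $a\neq0$.
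Taking their product, we may assume there is a single $a$.
We must bound $\dim V_\lambda/aV_\lambda$.

Polynomial functions are dense in the continuous functions on $J_0$, so $a$ acts non-trivially on some $V_{\lambda_0}$.
Let $O\supset\Z_p$ be a complete discrete valuation ring with uniformiser $\varpi$ and infinite residue field, whose fraction field splits $G$.
Let $\mathfrak g$ be the Lie algebra of the Chevalley model over $O$, and let $\widehat U$ be the $p$-adic completion of $U(p\mathfrak g)$.
If $\log J_0\subset p^2\mathfrak g$, then $a$ acts on all $V_\lambda$ through one element of $\widehat U$, again written $a$.

The completed Verma module $\mathcal V_\lambda$ of $\widehat U$ has underlying space $\widehat U(p\mathfrak n^-)$.
Its reduction modulo $\varpi$ is a polynomial ring $P$ in the $\nu$ variables $pX_\alpha$, $\alpha<0$.
Replace $a$ by a conjugate under $G(O)$ whose operator norm $|\varpi^c|$ on $\mathcal V_{\lambda_0}$ is maximal; this does not change $\dim V_\lambda/aV_\lambda$.
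Conjugation by the root subgroup of $\alpha$ gives a restricted power series $a+u[X_\alpha,a]+\cdots$ in $u$, all of whose values at $u\in O$ have norm at most $|\varpi^c|$.
Since the residue field is infinite, its coefficients obey the same bound.
Thus $[pX_\alpha,a]$ has norm at most $|p\varpi^c|$.
It follows that $\varpi^{-c}a$ acts $P$-linearly on $P$, hence as multiplication by a polynomial $f\neq0$.

For every $\lambda\equiv\lambda_0\bmod p^{c+1}$, the operator $\varpi^{-c}a$ preserves $\mathcal V_\lambda$ and has the same reduction $f$.
The image of $\mathcal V_\lambda$ in $V_\lambda$ is a lattice, whose reduction is spanned by monomials of degree $O(|\lambda|)$.
Therefore $\dim V_\lambda/aV_\lambda=O(|\lambda|^{\nu-1})$.
Take $\lambda_j=\lambda_0+jp^{c+1}\lambda'$ for a sufficiently general dominant regular $\lambda'$ and large $j$.
\end{proof}

For regular $\lambda$, the interior cohomology $H^d_!(-,V_\lambda)$ is the cuspidal cohomology \cite{LiS}.
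In particular it is a direct sum of finite parts $\pi_f$ of cuspidal representations.

\begin{thm}\label{thm:detect}
Let $e\in\cE$ be non-zero.
Then for some $\pi\in\cP$, $e$ is non-zero on the $\pi_f$-isotypic part of $\varinjlim_KH^d_!(X_K,V_\lambda)$.
In particular $\cE\to\prod_{\pi\in\cP}\End(V_\pi)$ is injective.
\end{thm}

\begin{proof}
\emph{(a) The operator $e$ has positive rank.}
By Poincar\'e duality, Proposition \ref{prop:small} and Lemma \ref{lem:negligible},
\[
\varprojlim_{K'}H_d^{\mathrm{BM}}(X_{K'},\Z_p)=H^d\RHom_K(C^\infty(K,\Q_p/\Z_p),\cC)=\Hom_K(C^\infty(K,\Q_p/\Z_p),N).
\]
So every non-zero element of the left side has non-zero intersection number, at some finite level, with some element of $N^\vee$.
Choose $y\in N^\vee$ with $e^\vee y\neq0$.
By Theorem \ref{thm:HJ}, the previous sentence applies to $e^\vee y$.
Hence there are a neat tame level $U$ and a uniform $J\subset G(\Q_p)$ such that the image of $e^\vee y$ in $\widetilde H_d(U)=\varprojlim_{J'}H_d(X_{UJ'},\Z_p)$ is not in the kernel of the $\Lambda(J)$-valued intersection pairing.
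This image is then not $\Lambda(J)$-torsion.
Thus there is $c>0$ such that $e^\vee\widetilde H_d(U)$ has rank $c/\vol(J)$ over $\Lambda(J)$, for every compact open $J$.

\emph{(b) Growth in the weight.}
Let $\cH_\lambda=\varinjlim_JH^d(X_{UJ},V_\lambda)$, with interior part $\cH_{\lambda,!}$.
The space $\cH_\lambda^J$ is computed by tensoring a finite free complex over $\Lambda(J)$ with $V_\lambda$, and $e$ is a chain map of that complex.
The rank of $e$ on $H^d$ is
\[
\rk\begin{pmatrix}\partial^d&0\\ e&\partial^{d-1}\end{pmatrix}-\rk\partial^d-\rk\partial^{d-1},
\]
both after tensoring with $V_\lambda$ and over the ring of fractions.
For any finite list of subgroups $J$, Lemma \ref{lem:approx} therefore gives generic weights $\lambda_j$ with
\begin{equation}\label{eq:growth}
\dim(e\cH_{\lambda_j})^J=\frac{c}{\vol(J)}\dim V_{\lambda_j}+O(j^{\nu-1}).
\end{equation}
By Kostant's theorem the boundary cohomology at a fixed level has dimension $O(j^{\nu-1})$, as proper Levi subgroups have fewer than $\nu$ positive roots.
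So \eqref{eq:growth} also holds for $e\cH_{\lambda_j,!}$.

\emph{(c) Euler--Poincar\'e characteristics.}
Fix $\mathfrak p|p$ and a level $J^{\mathfrak p}$ at the other places above $p$.
For each facet $\mathcal F$ of a chamber in the building of $\Sp_{2n}(F_{\mathfrak p})$, let $J_{\mathcal F}$ be the product of $J^{\mathfrak p}$ with the image of the corresponding parahoric subgroup.
We use two facts, due to Serre and to Casselman; see \cite[\S2]{Kot}.
First, $\sum_{\mathcal F}(-1)^{\dim\mathcal F}\vol(J_{\mathcal F})^{-1}\neq0$.
Second, for an irreducible unitary $\pi_p$, the sum $\sum_{\mathcal F}(-1)^{\dim\mathcal F}\dim\pi_p^{J_{\mathcal F}}$ vanishes unless $\pi_{\mathfrak p}$ is a character or a twist of Steinberg.
By \eqref{eq:growth} and the first fact, this alternating sum is non-zero for $e\cH_{\lambda_j,!}$ when $j$ is large.
A cuspidal representation has no one-dimensional local component, by strong approximation.
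So $e$ is non-zero on a cuspidal summand which is a twist of Steinberg at $\mathfrak p$.
\end{proof}

\begin{remark}\label{rem:finite}
We regard $\cE$ as a compact subring of $\prod_{\pi\in\cP}\End(V_\pi)$.
By compactness, a family $(e_\pi)$ lies in $\cE$ as soon as, for each finite $\cP_0\subset\cP$, some element of $\cE$ acts as $e_\pi$ for all $\pi\in\cP_0$.
\end{remark}

\section{Plectic Galois action on cohomology}\label{se:plectic}

From now on $K_R=\prod_{\ell\in R}G(\Z_\ell)$.

\subsection{Local operators and their limits}

Let $\gamma\in\Gamma_\Q$, let $\Pi$ be its set of cycles on $\Sigma$, and choose a base point $\tau_o$ in each $o\in\Pi$.
The group $\hH^\Pi$ acts on $W^{\otimes\Sigma}$, the $o$-th factor acting diagonally on the factors indexed by $o$.
Let $\cB$ be the ring of conjugation-equivariant morphisms
\[
\hH^\Pi\longrightarrow\End(W^{\otimes\Sigma})
\]
over $\Z_p$.
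Rings of this kind were made to act on the cohomology of Shimura varieties by Xiao--Zhu \cite{XZ}.
The ring $\cB$ contains the invariant functions on $\hH^\Pi$.
It also contains commuting elements $\phi_o$: at the point $(x_o)_o$, the operator $\phi_o$ applies $x_o$ to the factor $\tau_o$ and then permutes the factors in $o$ cyclically as $\gamma$ does.
Thus $\phi_o^{|o|}$ is the diagonal action of $x_o$.
Put $\phi=\prod_o\phi_o$.

\begin{prop}\label{prop:local}
Let $\gamma$ be a Frobenius element at a prime $\ell\notin R\cup\{p\}$ unramified in $F$, so that $\Pi$ is the set of places above $\ell$.
Let $\cO$ be an unramified extension of $\Z_p$ of degree at most $2$ containing $\sqrt\ell$.
There is a homomorphism $\beta\colon\cB\to\cE\otimes\cO$ with $\ell^{d/2}\beta(\phi)=\gamma$.
Invariant functions map to elements of the Bernstein centre of $G(\Q_\ell)$, which act on unramified representations by evaluation at the Satake parameter.
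\end{prop}

\begin{proof}
We recall two results.
By \cite[Thm I and \S1.4]{DHKZ2}, which extends \cite[Thm IV]{DHKZ1} to abelian type, for each sufficiently small level $K^\ell$ away from $\ell$ there is a $G(\Q_\ell)\times W_{\Q_\ell}$-equivariant isomorphism
\[
R\Gamma(\Sh_{K^\ell,\Qbar_\ell},\cO/p^k)\cong i_1^*T_\mu\mathcal F[-d](-\tfrac d2).
\]
Here $\mathcal F$ is the direct image of the constant sheaf from the Igusa stack to $\mathrm{Bun}_G$, $T_\mu$ is the Hecke operator of the representation $W^{\otimes\Sigma}$ of ${}^LG$, and $i_1^*$ is restriction to the trivial bundle.
The isomorphism arises from a Hecke-equivariant Cartesian diagram, so it is natural in $K^\ell$ and $k$.

Next, $\hH^\Sigma$ is simply connected, so the spectral action of \cite[Thm X.0.1]{FS} is defined over $\cO$.
It identifies $T_\mu$ with the action of the vector bundle attached to $W^{\otimes\Sigma}$ on the stack of $L$-parameters, with its tautological action of $W_{\Q_\ell}$.
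Functions on the stack act on $i_1^*$ through the Bernstein centre, compatibly with the Satake isomorphism \cite[Thm I.9.6]{FS}.

Evaluation at $\gamma$ maps the stack of $L$-parameters to $\hH^\Sigma\gamma/\hH^\Sigma\cong\hH^\Pi/\hH^\Pi$.
Our vector bundle is pulled back from this quotient, where its endomorphism ring is $\cB\otimes\cO$ and $\gamma$ acts as $\phi$.
So $\cB$ acts on the cohomology above, naturally in $K^\ell$ and $k$.
In the limit it acts on $N\otimes\cO$, commuting with $\bG$.
Now apply Theorem \ref{thm:rigid}\eqref{rig2}.
\end{proof}

\begin{prop}\label{prop:limit}
Let $\gamma\in\Gamma_\Q$ be arbitrary, and let $\cO$ be the unramified quadratic extension of $\Z_p$.
\begin{enumerate}
\item\label{lim1} On each $V_\pi$, $\gamma$ is killed by its characteristic polynomial on $\WW_\pi$.
\item\label{lim2} If $\gamma$ fixes $\tau$, then $\gamma=\varphi\varphi'$ with commuting $\varphi,\varphi'\in\cE\otimes\cO$. On each $V_\pi$, and for either embedding $\cO\to\Qbar_p$, these are killed by the characteristic polynomials of $\gamma$ on the $\tau$-th factor of $\WW_\pi$ and on the product of the other factors, respectively.
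\item\label{lim3} If $\gamma\in\Gamma^1_\Q$, there is a homomorphism $\beta_\gamma\colon\cB\to\cE$ with $\beta_\gamma(\phi)=\gamma$. Invariant functions act on $V_\pi$ by evaluation at the point $\big(\rho_\pi(s_{\tau_o}^{-1}\gamma^{|o|}s_{\tau_o})\big)_o$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\gamma$ as a limit of Frobenius elements at primes $\ell\to\infty$ which induce the same permutation of $\Sigma$.
Take the limit of the homomorphisms of Proposition \ref{prop:local}.
For \eqref{lim2}, let $\varphi$ be the limit of $\ell^{n(n+1)/4}\beta(\phi_{\{\tau\}})$.
For \eqref{lim3}, note that $\ell\to1$ in $\Z_p$; work over $\Z_p$ and choose $\sqrt\ell\to1$.
For a given $\pi$, Theorem \ref{thm:KS}\eqref{KS1} applies to all but finitely many terms.
The assertions follow from this, the Cayley--Hamilton theorem in $\cB$, and continuity.
\end{proof}

In particular, let $z$ be an invariant function on $\hH$ and let $x\in\Gamma_F^1$.
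Since $x$ fixes a point of $\Sigma$, there is an element $z(x)\in\cE$ which acts on each $V_\pi$ as the scalar $z(\rho_\pi(x))$.

\subsection{The action of \texorpdfstring{$\Gamma_F^\Sigma$}{the base group}}\label{sse:base}

The following lemma is a version of the semisimplicity criteria of Boston--Lenstra--Ribet \cite{BLR} and Nekov\'a\v{r} \cite{Ne2}.

\begin{lem}\label{lem:isotypic}
For $\pi\in\cP$ we have $V_\pi=M_\pi\otimes\WW_\pi$ as $\Gamma_\Q$-modules, with trivial action on $M_\pi=\Hom_{\Gamma_\Q}(\WW_\pi,V_\pi)$.
\end{lem}

\begin{proof}
Let $\mathcal G$ be the Zariski closure of $\Gamma_\Q$ in $\GL(V_\pi)\times\GL(\WW_\pi)$, and let $\mathcal G'$ be its image in $\GL(\WW_\pi)$.
Up to scalars, the identity component of $\mathcal G'$ is the image of $\hH^\Sigma$.
Proposition \ref{prop:limit}\eqref{lim1} extends to all elements of $\mathcal G$.
So the kernel $\mathcal U$ of $\mathcal G\to\mathcal G'$ is unipotent, and there is a Levi decomposition $\mathcal G=\mathcal U\rtimes\mathcal G'$.

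Let $\mathcal T\subset\mathcal G'$ be the standard maximal torus.
Its weights on $V_\pi$ are among those on $\WW_\pi$, which form one Weyl orbit and have multiplicity one.
Hence $V_\pi=M\otimes\WW_\pi$ as $\mathcal G'$-modules, for a representation $M$ of $\pi_0(\mathcal G')$.
The weights of $\Lie\mathcal U\subset\End(V_\pi)$ lie in the root lattice.
So if $\mathcal U\neq1$, then $\Lie\mathcal U$ contains a $\mathcal T$-fixed vector $X\neq0$.
For general $t\in\mathcal T$, the element $t\exp X$ is killed on $V_\pi$ by a separable polynomial but is not semisimple.
This contradiction shows that $\mathcal U=1$.

Each component of $\mathcal G'$ contains a scalar multiple $g$ of a permutation of the factors.
For very general $t\in\mathcal T$, the eigenvalue $\epsilon$ of $gt$ on the highest weight line of $\WW_\pi$ is not a root of unity times any other eigenvalue.
If $\zeta$ is an eigenvalue of $g$ on $M$, then $\zeta\epsilon$ is an eigenvalue of $gt$ on $V_\pi$, hence on $\WW_\pi$.
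So $\zeta=1$.
\end{proof}

We let $\plecgp$ act on $V_\pi$ through the factor $\WW_\pi$.
This extends the action of $\Gamma_\Q$ and involves no choices.

\begin{defn}
An element of $\plecgp$ is \emph{integral} if the family of operators it defines on the $V_\pi$ lies in $\cE$.
\end{defn}

The integral elements form a closed submonoid, hence a closed subgroup, of $\plecgp$.
It contains $\Gamma_\Q$.

\begin{prop}\label{prop:base}
Every element of $\Gamma_F^\Sigma$ is integral.
\end{prop}

\begin{proof}
Fix $\tau\in\Sigma$ and a finite set $\cP_0\subset\cP$.
For $x\in\Gamma_F$ put $\gamma=s_\tau xs_\tau^{-1}$.
Let $a_i$ be the eigenvalues of $\gamma$ on the $\tau$-th factor of $\WW_\pi$, and $b_m$ those on the product of the other factors.
By Theorem \ref{thm:KS}\eqref{KS3}, for $x$ in a dense open subset of $\Gamma_F$ we have $a_ib_m\neq a_{i'}b_{m'}$ whenever $i\neq i'$, for all $\pi\in\cP_0$.

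For such $x$, write $\gamma=\varphi\varphi'$ as in Proposition \ref{prop:limit}\eqref{lim2}.
Then $\varphi$ is semisimple on $V_\pi$, and on its $a_i$-eigenspace the eigenvalues of $\gamma$ are among the $a_ib_m$.
This determines $\varphi$ on $V_\pi$, so it acts as $x^{(\tau)}$.
The same is true of the conjugate of $\varphi$ under $\Gal(\cO/\Z_p)$, and hence of their average, which lies in $\cE$.
We conclude by continuity and Remark \ref{rem:finite}.
\end{proof}

\subsection{Auxiliary primes}\label{sse:aux}

We use primes and level structures of the kind introduced by Taylor--Wiles \cite{TW}, but with no condition on the residual Frobenius.
Call an invariant function $z$ on $\hH$ a \emph{discriminant} if $z|_{\hT}=\prod_{\chi\in B}(1-\chi)$ for a finite Weyl-stable multiset $B$ of non-zero elements of the root lattice.
Fix such a $z$, and a cocharacter $\eta$ of $\hT$ which is not orthogonal to any element of $B$.
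The Laurent polynomial $D(t)=z(\eta(t))$ is non-zero modulo $p$, and $D(t)=D(t^{-1})$.

An \emph{auxiliary datum} $(q,w,\sigma)$ consists of a prime $q\notin R\cup\{p\}$ split completely in $F$, a place $w|q$, and an element $\sigma$ of an inertia group of $\Gamma_F$ at $w$.
We require that $\sigma$ generates a pro-$p$ group and maps, by class field theory, to a generator $t$ of $\Theta_q$.
View $\eta$ as a character of the diagonal torus of $\PGSp_{2n}$.
It defines a homomorphism from the Iwahori subgroup $\mathrm{Iw}_w$ to $\F_q^\times$, and then to $\Theta_q$.
Taking $\eta$ primitive, we may assume that this homomorphism is onto.
Let $K_q'\subset G(\Z_q)$ be the product of its kernel with the groups $\PGSp_{2n}(\cO_{F_{w'}})$ for the other places $w'|q$.

Let $Q$ be a finite set of primes outside $R\cup\{p\}$, and let $Y$ be a finite $\Z/p^k[G(\Z_Q)]$-module.
We write $\cC_Q(Y)=\RHom_{G(\Z_Q)}(Y^\vee,\cC)$.
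This is the complex $\cC(Y)$ for the set $R\cup Q$, so Theorem \ref{thm:rigid} applies to it.
The ring $\cE$ acts on it, naturally in $Y$.

\begin{lem}\label{lem:TW}
Let $k\geq1$, and let $(q,w,\sigma)$ be an auxiliary datum with $|\Theta_q|$ sufficiently large in terms of $k$ and $D$.
There are a $G(\Z_q)$-module $\cY$, finite free over $\Z/p^k$, and equivariant maps $a\colon\cY\twoheadrightarrow\Z/p^k$ and $b\colon\Z/p^k\hookrightarrow\cY$, with the following properties.
\begin{enumerate}
\item\label{tw1} The element $z(\sigma)$ acts on $\cC_{\{q\}}(\cY)$ as $ba$. More generally, it acts as $ba\otimes1$ on $\cC_{\{q,q'\}}(\cY\otimes Y')$ for a finite $\Z/p^k[G(\Z_{q'})]$-module $Y'$, $q'\neq q$.
\item\label{tw2} If $e\in\cE$, and $z(\sigma)e$ kills $V_\pi$ for all $\pi\in\cP$ with $\pi^{K'_q}\neq0$, then $e=0$ on $\cC_{\{q\}}(\Z/p^k)$.
\end{enumerate}
\end{lem}

\begin{proof}
The ring $A=(\Z/p^k)[[t-1]]/((t-1)D)$ is finite free over $\Z/p^k$.
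So it is a quotient of $\Z/p^k[\Theta_q]$ when $\Theta_q$ is large.
We have $DA\cong\Z/p^k$.
Hence $D\cdot\Ind A=\Ind\Z/p^k$, where induction is from $\mathrm{Iw}_w$ to $\PGSp_{2n}(\cO_{F_w})$.
Let $\cY\subset\Ind A$ be the preimage under $D$ of the constant functions $\Z/p^k\subset\Ind\Z/p^k$.
Let $a$ be multiplication by $D$, and let $b$ be the inclusion of the constants.
The kernel of $a$ is $\Ind(A/DA)$, so $\cY$ is free.

The module $\cY$ is a $\Theta_q$-equivariant subquotient of $\Ind_{K_q'}^{G(\Z_q)}\Z/p^k$.
Let $\cC'$ be the complex $\cC$ for the level $K_RK'_q$ at $R\cup\{q\}$.
By the left exactness in Theorem \ref{thm:rigid}\eqref{rig1}, an element of $\cE[\Theta_q]$ which vanishes on $\cC'$ vanishes on $\cC_{\{q\}}(\cY)$ and on $\cC_{\{q,q'\}}(\cY\otimes Y')$.
Vanishing on $\cC'$ can be tested by Theorem \ref{thm:detect}.

Suppose that a character $\psi$ of $\Theta_q$ occurs in $\pi^{K'_q}$.
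Then $\pi_w$ is a subquotient of a principal series whose character is $\psi\circ\eta$ on the maximal compact subgroup of the torus.
By Theorem \ref{thm:KS}\eqref{KS2}, $z(\rho_\pi(\sigma))=D(\psi(t))$.
Thus $z(\sigma)-D(t)$ vanishes on $\cC'$, which proves \eqref{tw1}.
In \eqref{tw2}, $z(\sigma)e$ vanishes on $\cC'$, so $bea=0$ on $\cC_{\{q\}}(\cY)$.
Left exactness lets us cancel $a$ and $b$.
\end{proof}

Two auxiliary primes behave like a regular sequence of length two.
This gives the following form of Hartogs' principle.

\begin{prop}\label{prop:hartogs}
Let $z$ be a discriminant and let $s\in\prod_\pi\End(V_\pi)$.
If $z(x)s\in\cE$ for all $x\in\Gamma_F^1$, then $s\in\cE$.
\end{prop}

\begin{proof}
Put $S_x=z(x)s$, so that $z(x)S_{x'}=z(x')S_x$ in $\cE$.
Fix $k$ and choose two auxiliary data as in Lemma \ref{lem:TW}, at primes $q\neq q'$ larger than $k$.
Denote the objects belonging to the second by a prime, and put $Q=\{q,q'\}$.
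By Lemma \ref{lem:TW}\eqref{tw1},
\[
(b'a')S_\sigma=(ba)S_{\sigma'}\qquad\text{on }\cC_Q(\cY\otimes\cY').
\]
The right side vanishes when restricted to $\cC_Q(\ker a\otimes\cY')$, and when composed with the map to $\cC_Q(\operatorname{coker}b\otimes\cY')$.
By Theorem \ref{thm:rigid}\eqref{rig1} we can cancel $a'$ and $b'$.
So the endomorphism $S_\sigma$ of $\cC_Q(\cY)$ vanishes on $\cC_Q(\ker a)$ and maps to zero in $\cC_Q(\operatorname{coker}b)$.
By the same theorem, $S_\sigma=bs_ka$ for a unique endomorphism $s_k$ of $\cC_Q(\Z/p^k)$.
Cancelling $a$ and $b$ in $z(x)S_\sigma=z(\sigma)S_x$ gives
\begin{equation}\label{eq:sk}
z(x)s_k=S_x\qquad\text{on }\cC_Q(\Z/p^k),\text{ for all }x\in\Gamma_F^1.
\end{equation}

The functor $H^d\cC_Q(-)$ is right exact.
So by Theorem \ref{thm:rigid}\eqref{rig1}, $s_k$ induces compatible endomorphisms of $\cC_Q(\Z/p^m)$ for $m\leq k$.
For fixed $K$ and $m$, it therefore acts on the finite group $H^d(X_K,\Z/p^m)$ once $k$ is large.
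Any given transition map or Hecke translation between such groups commutes with $s_k$ for large $k$.
The limit of the $s_k$ is thus an element $s'\in\End_\bG(N)=\cE$, and $z(x)s'=S_x$ by \eqref{eq:sk}.
For each $\pi$ there is $x$ with $z(\rho_\pi(x))\neq0$, so $s'=s$.
\end{proof}

\subsection{Transpositions}\label{sse:transp}

Let $g\in\Gamma_\Q$ lie in an inertia group at a prime of $R$.
Let $o$ be its cycle through the inclusion $\tau_o\colon F\subset\Qbar$, and put $f=|o|$.
Choose the coset representatives so that $s_{\tau_o}=1$ and $s_{g^i\tau_{o'}}=g^is_{\tau_{o'}}$ for each cycle $o'\in\Pi$ and $0\leq i<|o'|$.
All coordinates of $g$ then lie in inertia groups above $R$.
By Theorem \ref{thm:KS}, $\rho_\pi$ maps them into the centre $\{\pm1\}$ of $\hH$.
So
\begin{equation}\label{eq:gperm}
\text{on every }\WW_\pi,\text{ the element }g\text{ permutes the factors, up to signs.}
\end{equation}
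This is the only place where the condition on the level at $R$ is used.

As $p$ is odd, the trace form of the standard representation is perfect on $\mathfrak h$.
Let $\Omega\in\mathfrak h\otimes\mathfrak h$ be its dual, and put
\[
C=\sum_{\{\tau,\tau'\}\subset o}\Omega_{\tau\tau'}\in\End(W^{\otimes\Sigma}),
\]
where the sum is over two-element subsets.
The operator $2C$ differs by a scalar from the Casimir operator for the diagonal action of $\mathfrak h$ on the factors in $o$.
We may view $C$ in two ways: as a constant element of $\cB$, or as the family of operators $1\otimes C$ on $V_\pi=M_\pi\otimes\WW_\pi$.
The heart of the proof is to compare the two.

\begin{prop}\label{prop:casimir}
The family $1\otimes C$ lies in $\cE$.
\end{prop}

\begin{proof}
Fix a finite set $\cP_0\subset\cP$ and put $m=2\cdot r!$.
For $h\in\Gamma_E^1$ close to $1$ and $\pi\in\cP_0$, define
\[
X=(X_{o'})_{o'\in\Pi}\in\mathfrak h^\Pi\otimes\Qbar_p,\qquad X_{o'}=\frac{m}{|o'|}\sum_{\tau\in o'}\log\rho_\pi(h_\tau).
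\]
It acts on $\WW_\pi$, and so on $V_\pi$.
By Theorem \ref{thm:KS}\eqref{KS3}, the Lie algebra of the image of $\Gamma_E^1$ spans $\mathfrak h^\Sigma\otimes\Qbar_p$.
So we can fix $h$ such that, for all $\pi\in\cP_0$, $X$ is regular semisimple and takes distinct values on distinct weights of $\hH^\Pi$ in $W^{\otimes\Sigma}$.
Let $\mathfrak t$ be the Cartan subalgebra containing $X_o$.
Fix also $x\in\Gamma_E^1$ such that $\mathfrak t$ and $\Ad\rho_\pi(x)\mathfrak t$ generate $\mathfrak h\otimes\Qbar_p$ for all $\pi\in\cP_0$.
For $y\in\Gamma_F$ write $y^o=\prod_{\tau\in o}y^{(\tau)}$; by Proposition \ref{prop:base} this is an element of $\cE$.

\emph{(a) A first limit.}
Let $(q,w,\sigma)$ be an auxiliary datum such that all $\pi\in\cP_0$ are unramified at $q$.
We construct $C_\sigma\in\cE$ with two properties.
\begin{enumerate}
\item[(i)] It commutes with $(g\sigma)^m$ in $\cE$.
\item[(ii)] On $V_\pi$ for $\pi\in\cP_0$, it commutes with $X$, it is killed by the minimal polynomial of $C$, and $\tr(C_\sigma^iX^{i'})=\tr((1\otimes C)^iX^{i'})$ for all $i,i'\geq0$.
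\end{enumerate}
Put $\gamma_j=g\sigma h^{j!}\in\Gamma_\Q^1$.
These elements permute $\Sigma$ as $g$ does, and they tend to $g\sigma$.
Let $C_j=\beta_{\gamma_j}(C)$, with $\beta_{\gamma_j}$ as in Proposition \ref{prop:limit}\eqref{lim3}, and let $C_\sigma=\lim C_j$.
In $\cB$ the element $C$ commutes with $\phi^m$.
So $C_j$ commutes with $\gamma_j^m$, and (i) follows.

Let $\pi\in\cP_0$.
The coordinates of $\sigma$ are pro-$p$ and map into $\{\pm1\}$ under $\rho_\pi$, so they map to $1$.
Let $(x_{j,o'})\in\hH^\Pi$ be the point of Proposition \ref{prop:limit}\eqref{lim3} for $\gamma_j$, and put $y_j=(x_{j,o'}^{m/|o'|})_{o'}$.
The value of $\phi^m$ at this point is $y_j$, and the action of $\gamma_j^m$ on $\WW_\pi$ is conjugate to $y_j$.
By \eqref{eq:gperm},
\begin{equation}\label{eq:deriv}
\lim_j\frac{y_j-1}{j!}=X=\lim_j\frac{\gamma_j^m-1}{j!}\qquad\text{on }\WW_\pi.
\end{equation}
So for large $j$, the point $(x_{j,o'})$ is regular semisimple, its centraliser is a maximal torus $T_j$, and $y_j$ separates the weights of $T_j$ in $W^{\otimes\Sigma}$.

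The fibre of the Chevalley map through this point is its reduced conjugacy class.
Hence $\cB\otimes\Qbar_p$ acts on $V_\pi$ through the quotient
\[
\End_{T_j}(W^{\otimes\Sigma})=\prod_\chi\End\big((W^{\otimes\Sigma})_\chi\big).
\]
The isotypic part for $\chi$ is the $\chi(y_j)$-eigenspace of $\gamma_j^m$.
By Lemma \ref{lem:isotypic} its dimension is $\dim M_\pi\cdot\dim(W^{\otimes\Sigma})_\chi$.
Therefore the pair $(C_j,\gamma_j^m)$ on $V_\pi$ is conjugate to the pair $(1\otimes C,1\otimes y_j)$.
Comparing traces and using \eqref{eq:deriv} gives (ii).

\emph{(b) Commutation with a Frobenius element.}
Let $z$ be the discriminant for which $B$ consists of the $(m/f)(\chi-\chi')$, where $\chi\neq\chi'$ are weights of $\hH$ in $W^{\otimes f}$.
Let $x_w\in\Gamma_F$ be a Frobenius element in the decomposition group containing $\sigma$.
We claim that $z(\sigma)[C_\sigma,x_w^o]$ kills $V_\pi$ for \emph{every} $\pi\in\cP$ with $\pi^{K'_q}\neq0$.

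The coordinates of $\sigma\in\Gamma_\Q$ are pro-$p$ inertia elements at the $r$ different places above $q$.
Since $\pi$ is spherical at all of them except $w$, only the coordinate at $\tau_o$ can act non-trivially.
Put $u=\rho_\pi(\sigma)$.
By \eqref{eq:gperm}, $(g\sigma)^m$ acts on $\WW_\pi$ as $u^{m/f}$ on each factor in $o$, and trivially on the others.

We may assume that $z(u)\neq0$.
Then $u$ is regular semisimple, so the monodromy operator at $w$ vanishes.
By Theorem \ref{thm:KS}\eqref{KS2}, inertia at $w$ acts modulo the centre through $\Theta_q$.
So conjugation by $\rho_\pi(x_w)$ sends $u$ to $\pm u$, and in fact to $u$, because $u$ has odd order.
Thus $\rho_\pi(x_w)$ lies, up to a scalar, in the maximal torus containing $u$.
As $u^{m/f}$ separates the weights of $W^{\otimes f}$, the operator $x_w^o$ on $V_\pi$ is a polynomial in $(g\sigma)^m$.
The claim now follows from (i).

By Lemma \ref{lem:TW}\eqref{tw2}, if $|\Theta_q|$ is large in terms of $k$, then
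\begin{equation}\label{eq:commute}
[C_\sigma,x_w^o]=0\qquad\text{on }\cC_{\{q\}}(\Z/p^k).
\end{equation}

\emph{(c) A second limit.}
Write $x$ as a limit of Frobenius elements $x_w$ at primes $q\to\infty$.
Since $x\in\Gamma_E^1$, these primes eventually split completely in $F$, and $|\Theta_q|\to\infty$.
Complete them to auxiliary data, and let $C_\infty=\lim C_\sigma\in\cE$.
Every element of $N$ comes from $\cC_{\{q\}}(\Z/p^k)$ for some $k$ and all large $q$.
So \eqref{eq:commute} shows that $C_\infty$ commutes with $x^o$.
Moreover $C_\infty$ inherits property (ii).

Let $\pi\in\cP_0$, and let $\mathfrak h$ act on $V_\pi$ diagonally through the factors in $o$.
Elements of $\mathfrak t$ act as polynomials in $X$.
So $C_\infty$ commutes with $\mathfrak t$ and with $\Ad\rho_\pi(x)\mathfrak t$, hence with $\mathfrak h$.
By (ii), $C_\infty$ is semisimple, and for each scalar $c$ the $c$-eigenspaces of $C_\infty$ and of $1\otimes C$ are $\mathfrak h$-submodules with the same character.
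The second is a sum of isotypic components of $V_\pi$, so the two coincide.
Thus $C_\infty=1\otimes C$ on $V_\pi$, and we conclude by Remark \ref{rem:finite}.
\end{proof}

\begin{prop}\label{prop:swap}
The transposition $s$ of two elements $\tau,\tau'\in o$ is integral.
\end{prop}

\begin{proof}
Let $\cB_0$ be the ring of maps $\hH\to\End(W^{\otimes o})$ generated by the invariant functions over $\Z_p$, the constant $C$, and the actions of the variable $x\in\hH$ on the individual factors.
By Propositions \ref{prop:limit}, \ref{prop:base} and \ref{prop:casimir}, evaluating an element of $\cB_0$ at $\rho_\pi(x)$, for a fixed $x\in\Gamma_F^1$, gives an element of $\cE$.
Let $z$ be the discriminant for which $B$ consists of the differences of distinct weights of $W$.
By Proposition \ref{prop:hartogs}, it suffices to show that $z^cs\in\cB_0$ for some $c$.

Equivariant maps are determined by their restrictions to $\hT$.
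Put $A=\Z_p[\hT][1/z]$.
By Lagrange interpolation, the $A$-algebra generated by $\cB_0$ contains the projectors onto all tensor products of weight lines.
Let $\alpha$ be a root, and let two such tensors differ by $\alpha$ at $\tau$ and by $-\alpha$ at $\tau'$.
The corresponding matrix entry of $C$ is a unit, since $W$ is minuscule and $p$ is odd.
So the $A$-algebra contains this matrix unit.
With $\alpha$ short, such a move exchanges one sign between the weights at $\tau$ and $\tau'$.
Hence any two weights can be exchanged by a sequence of moves, and
\[
s=\sum_if_ib_i\qquad\text{with }f_i\in A,\ b_i\in\cB_0.
\]

The Weyl group $\mathcal W$ fixes $s$ and the $b_i$.
It acts freely on $\operatorname{Spec}A$, because $\hH$ is simply connected and $B$ contains all roots.
So $A/A^{\mathcal W}$ is finite \'etale, and some $f_0\in A$ has trace $1$.
Then $s=\sum_i\operatorname{Tr}(f_0f_i)b_i$.
Finally $A^{\mathcal W}=\Z_p[\hH]^{\hH}[1/z]$, which proves the claim.
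\end{proof}

Let $F_R$ be the largest subfield of $F$ unramified at all primes of $R$.
Let $\plecgp_R\subset\plecgp$ be the open subgroup generated by $\Gamma_\Q$ and by all elements whose permutation preserves each fibre of $\Sigma\to\Hom(F_R,\Qbar)$.
It contains $\Gamma_F^\Sigma$, and it equals $\plecgp$ if $F_R=\Q$.

\begin{thm}\label{thm:main}
There is a unique lift of $\cC$ to $D(\plecgp_R\times\bG)$ for which $\plecgp_R$ acts on each $V_\pi=M_\pi\otimes\WW_\pi$ through $\WW_\pi$.
Its restriction to $\Gamma_\Q$ is the \'etale cohomology complex with its Galois action.
\end{thm}

\begin{proof}
The subgroup of integral elements contains $\Gamma_\Q$ and $\Gamma_F^\Sigma$.
Let $g$ be any inertia element at a prime of $R$, and let $\tau\in\Sigma$ with $g\tau\neq\tau$.
Conjugating by $\Gamma_\Q$ and applying Proposition \ref{prop:swap}, we see that the transposition of $\tau$ and $g\tau$ is integral.
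The orbits on $\Sigma$ of the group generated by these $g$ are the fibres of $\Sigma\to\Hom(F_R,\Qbar)$.
So the transpositions obtained generate the symmetric group of each fibre, and all of $\plecgp_R$ is integral.

By Remark \ref{rem:finite} we get a continuous homomorphism $\plecgp_R\to\cE^\times$ which extends the Galois action.
It is the only one with the stated action on the $V_\pi$.
Theorem \ref{thm:rigid}\eqref{rig3}, applied to $\plecgp_R$ and to $\Gamma_\Q$, gives both assertions.
\end{proof}

Theorem \ref{thm:A} is the case $F_R=\Q$, combined with \eqref{eq:finitelevel}.
By Theorem \ref{thm:detect}, the lifts are also compatible with enlarging $R$.

\section{Compatibility with connected components}\label{se:pi0}

Assume that $F_R=\Q$.
Let $P\colon\plecgp\to\Gamma_F^{\mathrm{ab}}$ be the product of the coordinates; on $\Gamma_\Q$ it is the transfer \cite[Lemma 3.4]{Le}.
The similitude character and class field theory identify $\pi_0(\varprojlim_KX_K)$ with the largest quotient of $\Gamma_F^{\mathrm{ab}}$ which has exponent $2$ and is unramified above $R$.

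\begin{prop}
The action of $\alpha\in\plecgp$ on $H^0(\cC)$ is induced by multiplication by $P(\alpha)$ on the set of connected components.
\end{prop}

For $n=1$ this is the action of \cite[Def.\ 4.8]{Le}, pushed forward from $\GL_2$ to $\PGL_2$.

\begin{proof}
The group $H^0(\cC)$ is spanned by the functions $e_\psi$ given by the quadratic characters $\psi$ of $\Gamma_F$ unramified above $R$.
By the reciprocity law, $\Gamma_\Q$ acts on $e_\psi$ through $\psi\circ P$.
Multiplication by $e_\psi$ normalises $\cE$ and carries $V_\pi$ to $V_{\pi\otimes\psi}$, and $\WW_{\pi\otimes\psi}\cong\WW_\pi\otimes(\psi\circ P)$.
By Theorem \ref{thm:detect}, it therefore commutes with $\alpha$ up to the sign $\psi(P(\alpha))$.
It remains to show that the character $\epsilon$ by which $\plecgp$ acts on the constant functions is trivial.

Let $x\in\Gamma_F$.
In the proof of Proposition \ref{prop:limit}\eqref{lim2}, take the limit of the characteristic polynomials of $\ell^{n(n+1)/4}\phi_{\{\tau\}}$.
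This gives a monic $Q_x\in(\cE\otimes\cO)[T]$ which acts on each $V_\pi$ as the characteristic polynomial of $x$ on $W_\pi$.
From the Satake parameter of the trivial representation, $Q_x$ acts on the constants as $\prod_i(T-\chi_{\mathrm{cyc}}(x)^{-j_i})$, with integers $j_i\geq0$ of which exactly one is $0$.

By Theorem \ref{thm:detect} we have $Q_x(x^{(\tau)})=0$.
So $\epsilon(x^{(\tau)})=\chi_{\mathrm{cyc}}(x)^{-j}$ for some $j\geq0$, a priori depending on $x$.
Let $\gamma\in\Gamma_E$ with $\chi_{\mathrm{cyc}}(\gamma)$ of infinite order.
Since $\prod_\tau\epsilon(\gamma_\tau^{(\tau)})=\epsilon(\gamma)=1$, all the exponents $j$ for the $\gamma_\tau$ vanish.
Such $\gamma$ are dense in $\Gamma_E$, so $\epsilon$ has finite order on $\Gamma_F^\Sigma$.
Hence $j=0$ whenever $\chi_{\mathrm{cyc}}(x)$ has infinite order, and by density $\epsilon$ is trivial on $\Gamma_F^\Sigma$.

Finally let $s$ transpose $\tau$ and $\tau'$, and put $\widetilde Q_x(T,T')=(Q_x(T)-Q_x(T'))/(T-T')$.
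Then
\[
(s-1)\,\widetilde Q_x(x^{(\tau)},x^{(\tau')})=0.
\]
Indeed, this identity is clear for a matrix $x$ with distinct eigenvalues, so it holds for all matrices, hence on each $V_\pi$ and in $\cE$.
On the constants it reads $(\epsilon(s)-1)Q_x'(1)=0$.
If $\chi_{\mathrm{cyc}}(x)$ has infinite order, then $1$ is a simple root of $Q_x$ there, so $\epsilon(s)=1$.
\end{proof}

\begin{thebibliography}{DHKZ2}

\bibitem[AB]{AB} K. Ardakov, K. Brown, \emph{Primeness, semiprimeness and localisation in Iwasawa algebras}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem[AW]{AW} K. Ardakov, S. Wadsley, \emph{On irreducible representations of compact $p$-adic analytic groups}, Ann. of Math. 178 (2013).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BLR]{BLR} N. Boston, H. Lenstra, K. Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris 312 (1991).

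\bibitem[CS]{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of non-compact unitary Shimura varieties}, Ann. of Math. 199 (2024).

\bibitem[DHKZ1]{DHKZ1} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.

\bibitem[DHKZ2]{DHKZ2} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.

\bibitem[DS]{DS} C. Davidescu, A. J. Scholl, \emph{Extensions in the cohomology of Hilbert modular varieties}, arXiv:2003.07827.

\bibitem[dJ]{dJ} A. J. de Jong, \emph{The moduli spaces of principally polarized abelian varieties with $\Gamma_0(p)$-level structure}, J. Algebraic Geom. 2 (1993).

\bibitem[FS]{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[Fu]{Fu} W. Fu, \emph{Sharp bounds on multiplicities of Bianchi modular forms}, Ann. of Math. 200 (2024).

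\bibitem[G\"o]{Go} U. G\"ortz, \emph{On the flatness of local models for the symplectic group}, Adv. Math. 176 (2003).

\bibitem[GS]{GS} L. Guerrero S\'anchez, H. Souza, \emph{Asymptotics of rational representations for algebraic groups}, arXiv:2405.17360.

\bibitem[HR]{HR} T. Haines, M. Rapoport, \emph{Shimura varieties with $\Gamma_1(p)$-level via Hecke algebra isomorphisms: the Drinfeld case}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem[HJ]{HJ} D. Hansen, C. Johansson, \emph{Perfectoid Shimura varieties and the Calegari--Emerton conjectures}, J. Lond. Math. Soc. 108 (2023); arXiv:2011.03951.

\bibitem[JP]{JP} Y. Jiang, L. Pan, \emph{Plectic Lie algebra action on Hilbert modular varieties}, arXiv:2609.34465.

\bibitem[Kos]{Kos} T. Koshikawa, \emph{On the generic part of the cohomology of local and global Shimura varieties}, preprint (2021).

\bibitem[Kot]{Kot} R. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988).

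\bibitem[KS]{KS} A. Kret, S. W. Shin, \emph{Galois representations for general symplectic groups}, J. Eur. Math. Soc. 25 (2023); arXiv:1609.04223.

\bibitem[Lan]{Lan} K.-W. Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, Princeton Univ. Press, 2013.

\bibitem[LS]{LS} K.-W. Lan, B. Stroh, \emph{Nearby cycles of automorphic \'etale sheaves}, Compos. Math. 154 (2018).

\bibitem[Lee]{Lee} S. Y. Lee, \emph{Semisimplicity of \'etale cohomology of certain Shimura varieties}, preprint (2022).

\bibitem[Leo]{Le} M. Leonhardt, \emph{Plectic Galois action on CM points and connected components of Hilbert modular varieties}, arXiv:2001.11097.

\bibitem[LiS]{LiS} J.-S. Li, J. Schwermer, \emph{On the Eisenstein cohomology of arithmetic groups}, Duke Math. J. 123 (2004).

\bibitem[LH1]{LH1} S. D. Li-Huerta, \emph{The plectic conjecture over function fields}, arXiv:2106.05382.

\bibitem[LH2]{LH2} S. D. Li-Huerta, \emph{The plectic conjecture over local fields}, arXiv:2208.09962.

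\bibitem[Mou]{Mou} A. Moussaoui, \emph{Centre de Bernstein dual pour les groupes classiques}, Represent. Theory 21 (2017).

\bibitem[Ne1]{Ne1} J. Nekov\'a\v{r}, \emph{Hidden symmetries in the theory of complex multiplication}, in: Algebra, arithmetic, and geometry, Vol. II, Progr. Math. 270 (2009).

\bibitem[Ne2]{Ne2} J. Nekov\'a\v{r}, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[NS]{NS} J. Nekov\'a\v{r}, A. J. Scholl, \emph{Introduction to plectic cohomology}, Contemp. Math. 664 (2016).

\bibitem[Pan]{Pan} L. Pan, \emph{Completed cohomology of Hilbert modular varieties below middle degree}, arXiv:2609.27310.

\bibitem[Sch]{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).

\bibitem[TW]{TW} R. Taylor, A. Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. 141 (1995).

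\bibitem[XZ]{XZ} L. Xiao, X. Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.

\end{thebibliography}
\end{document}
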